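\documentclass{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Maj}{Maj}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{crllr}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfntn}[thrm]{Definition}

\title{Majority is exactly stablest:\\ a bang-bang growth condition on the discrete cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Majority is Stablest theorem bounds the noise stability of a function with influences at most $\tau$ by that of a Gaussian half-space, up to an error that vanishes with $\tau$. We prove that this error is $O(\tau^2)$. For balanced Boolean functions this order is optimal, and we find the sharp asymptotic constant. The comparison with majority itself needs no error term: for each correlation and all large odd $m$, majority on $m$ bits is the most stable balanced Boolean function, in any number of variables, whose influences do not exceed its own. It is the only maximizer, up to permuting and negating variables. The proofs adapt a growth condition from bang-bang optimal control. As an application, for a large odd electorate, majority and its negation are the only transitive voting rules that minimize the probability of the Condorcet paradox.
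\end{abstract}

\section{Introduction}
Let $\rho\in(0,1)$. This paper is concerned with the optimization problem
\begin{align}\label{cost}
\sup_{n\ge1}\ \sup_{f\in\mathcal U_n}\Big\{\Stab_\rho(f):=\E\big[f(x)f(y)\big]\Big\},
\end{align}
subject to
\begin{align}\label{constraint}
\E f=\mu,\qquad \max_{i}\Inf_i(f)\le\tau .
\end{align}
The set $\mathcal U_n$ consists of all functions $f:\{-1,1\}^n\to[-1,1]$; those with values in $\{-1,1\}$ are called Boolean. The point $x$ is uniform on the cube and, given $x$, the bits $y_i$ are independent with means $\rho x_i$. The influence of the $i$th variable is $\Inf_i(f):=\frac14\E(f(x)-f(x^{\oplus i}))^2$, where $x^{\oplus i}$ is $x$ with its $i$th bit reversed. For odd $m$, each variable of $\Maj_m(x):=\sgn(x_1+\dots+x_m)$ has influence
\begin{align*}
\tau_m:=2^{1-m}\binom{m-1}{(m-1)/2}\sim\sqrt{\frac{2}{\pi m}}.
\end{align*}
A \emph{majority of $m$ literals} is a function $\sgn(z\cdot x)$, where $z\in\{-1,0,1\}^n$ has exactly $m$ nonzero entries. Finally, if $Z,Z'$ are standard Gaussians with correlation $\rho$ and $\E\sgn(Z-a)=\mu$, we put
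\begin{align*}
\Lambda_\rho(\mu):=\E\big[\sgn(Z-a)\sgn(Z'-a)\big],\qquad\text{so that}\qquad \Lambda_\rho(0)=\tfrac2\pi\arcsin\rho .
\end{align*}

Problem (\ref{cost})--(\ref{constraint}) arose in social choice \cite{Kalai} and in hardness of approximation \cite{KKMO}. The Majority is Stablest theorem of Mossel, O'Donnell and Oleszkiewicz \cite{MOO} bounds its value by $\Lambda_\rho(\mu)$ plus an error of order $\log\log(1/\tau)/\log(1/\tau)$. A discrete proof was given in \cite{DMN}, and functions that nearly attain the bound were described in \cite{MN}. The best error estimate we know of is due to Eldan, Mikulincer and Raghavendra \cite{EMR}, who obtained $\tau^{c}$ with a small exponent $c=c(\rho)$. Majority, however, exceeds $\Lambda_\rho(0)$ only by a quantity of order $\tau_m^2$. These results therefore leave two questions open. What is the true size of the error? Is majority actually a maximizer, or only an asymptotic one?

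We answer both. Theorem \ref{Trate} shows that
\begin{align*}
\Stab_\rho(f)\le\Lambda_\rho(\E f)+C\max_i\Inf_i(f)^2\qquad\forall f\in\mathcal U_n,
\end{align*}
where $C$ depends only on $\rho$ and on the distance of $\E f$ from $\pm1$. Theorem \ref{Texact} and Corollary \ref{Cbool} show that, for odd $m\ge m_0(\rho)$ and Boolean $f$,
\begin{align*}
\E f=0,\quad\max_i\Inf_i(f)\le\tau_m\qquad\Longrightarrow\qquad\Stab_\rho(f)\le\Stab_\rho(\Maj_m),
\end{align*}
with equality only for majorities of $m$ literals. Section \ref{Scondorcet} deduces an exact answer, for large odd electorates, to Kalai's question \cite{Kalai} about the symmetric voting rule most likely to give a rational outcome; the asymptotic answer is in \cite{MOO}. The numbers $C$ and $m_0$ come from compactness and are not explicit. Section \ref{Sassump} shows that $m_0$ has to depend on $\rho$.

The method is taken from the work of Dom\'inguez Corella, Jork and Veliov \cite{DJV} on affine optimal control. At a bang-bang control they require growth of the \emph{sum} of the first and second variations \cite[Assumption 2]{DJV}. The first variation is coercive when the switching function is small only on a set of small measure. It can then absorb a second variation of the wrong sign \cite[Theorem 6.3]{DJV}, as well as small perturbations of the switching function; see also \cite{CWW}. In our problem the control is $f$, the bang-bang candidates are threshold functions, and the second variation has the wrong sign in every direction. If the weights of a threshold function are at most $\eps$, replacing Gaussian variables by bits changes its switching function by $O(\eps)$. Quadratic growth should then limit the change of the optimal value to $O(\eps^2)$. We prove such a growth condition uniformly in $n$, together with the sharp term of order $\eps^2$.

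Several other ideas have precedents. A spectral analysis of perturbations near the boundary of an optimal set was used by Christ \cite{Christ}, and the second variation of Gaussian noise stability was studied by Heilman \cite{Heilman}. Lattice corrections in the central limit theorem go back to Esseen \cite{Esseen}. Deducing an exact extremal result from an approximate one is the stability method of extremal combinatorics.

\section{Preliminaries}
The number $\rho$ is fixed throughout. The letters $c,C$ denote positive constants that never depend on $n$. We write $\phi$ and $\Phi$ for the standard Gaussian density and distribution function, and $h_j$ for the orthonormal Hermite polynomials. For functions on $\R$ we use $\widehat F(\xi):=\int F(s)e^{-i\xi s}\,ds$.

A function $G$ on the cube is identified with its multilinear polynomial. We denote by $G^{=j}$ its part of degree $j$, by $G^{\le d}$ its part of degree at most $d$, and by $\hat G(i)$ the coefficient of $x_i$. Norms and scalar products refer to the uniform probability measure. Thus $\hat G(i)=\E\,\partial_iG$ and $\Inf_i(G)=\|\partial_iG\|_2^2$. In particular, $|\hat f(i)|\le\Inf_i(f)$ for Boolean $f$.

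Let $X$ be a standard Gaussian vector in $\R^n$ and put $\iota G:=G(X)$. The map $\iota$ is an $L^2$ isometry, and $\iota(G^{=j})$ lies in the $j$th Wiener chaos. Polynomials of degree at most $d$, on the cube or on Gauss space, satisfy the hypercontractive inequality
\begin{align}\label{hyper}
\|G\|_k\le(k-1)^{d/2}\|G\|_2\qquad\forall k\ge2,
\end{align}
see \cite[Chapters 9 and 11]{OD}. We use two further results, both in qualitative form. The first is a case of the invariance principle of \cite{MOO}.

\begin{thrm}\label{Tinv}
Let $G_N$ be functions on cubes of arbitrary dimensions, with bounded degrees and bounded $L^2$ norms. If $\max_i\Inf_i(G_N)\to0$, then
\begin{align*}
\E\dist(G_N,[-1,1])^2-\E\dist(\iota G_N,[-1,1])^2\to0.
\end{align*}
\end{thrm}

The second is Borell's inequality \cite{Borell} with its robust version \cite[Theorem 1.4]{MN}; see also \cite{Eldan,Jones}. Here $X,Y$ are standard Gaussian vectors with correlation $\rho$.

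\begin{thrm}\label{Tborell}
Every measurable $F:\R^n\to\{-1,1\}$ satisfies $\E[F(X)F(Y)]\le\Lambda_\rho(\E F)$. Suppose that the difference of the two sides tends to zero along a sequence $F_N$, in arbitrary dimensions, with $\limsup|\E F_N|<1$. Then there are half-spaces $A_N$ such that $\E|F_N-(2\cdot\one_{A_N}-1)|\to0$.
\end{thrm}

\subsection{The noise operator}
Put $T_rG:=\sum_jr^jG^{=j}$. For $|r|\le1$ we have $T_rG(x)=\E[G(y)\,|\,x]$, where the bits $y_i$ have conditional means $rx_i$. Hence $\Stab_r(f)=\langle f,T_rf\rangle$. The next lemma plays the part of the structural assumption of bang-bang control.

\begin{lmm}\label{Lslab}
Let $w\in\R^n$ be a unit vector, $S:=w\cdot x$ and $\eps:=\max_i|w_i|$. Let $a\in\R$, $t\ge\eps$ and $r\in(0,1)$.
\begin{itemize}
\item[(i)] $T_r\one_{\{|S-a|\le t\}}\le C_r\,t$ at every point of the cube.
\item[(ii)] If $G$ has degree at most $d$ and $k\ge0$ is even, then
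\begin{align*}
\E\big[G^k\one_{\{|S-a|\le t\}}\big]+\E\Big[\frac{G^k}{1+(S-a)^2/t^2}\Big]\le C_{d,k}\,t\,\|G\|_2^k .
\end{align*}
\item[(iii)] Every function $u$ on the cube satisfies
\begin{align*}
\langle u,T_ru\rangle\le C_r\|u\|_\infty\,\E\big[(\eps+\min\{1,|S-a|\})\,|u|\big].
\end{align*}
\end{itemize}
\end{lmm}

\begin{proof}
Given $x$, the variable $S(y)$ is a sum of independent terms, each within $2\eps$ of its mean, with total variance $1-r^2$. The Berry--Esseen theorem gives (i).

The first term in (ii) equals $\langle T_2(G^k),T_{1/2}\one_{\{|S-a|\le t\}}\rangle$. By (i) this is at most $C2^{dk}t\|G^k\|_2$, and (\ref{hyper}) applies. For the second term, use the same bound with $2^jt$ in place of $t$ and sum over $j\ge0$ with weights $4^{1-j}$.

Since $(x,y)$ is exchangeable,
\begin{align*}
\langle u,T_ru\rangle\le2\|u\|_\infty\,\E\big[|u(x)|\one_{\{|S(y)-a|\le|S(x)-a|\}}\big].
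\end{align*}
Conditioning on $x$ and using (i) proves (iii).
\end{proof}

\subsection{The control model}
\begin{dfntn}
A sequence $f_N\in\mathcal U_{n_N}$ is \emph{extremal} if $\E f_N$ converges to a point of $(-1,1)$,
\begin{align*}
\max_i\Inf_i(T_\rho f_N)\to0,\qquad\text{and}\qquad\Stab_\rho(f_N)\ge\Lambda_\rho(\E f_N)-o(1).
\end{align*}
\end{dfntn}

Until Proposition \ref{Pgrowth} we work with a fixed extremal sequence, discard finitely many terms when needed, and usually omit the index $N$. Limits and the symbols $o,O$ refer to $N\to\infty$. Define $a$ by $\E\sgn(Z-a)=\E f$. The numbers $a$ converge, and in limiting formulas functions of $a$ are evaluated at the limit. Put
\begin{align*}
\mathbf c:=(\hat f(1),\dots,\hat f(n)),\qquad w:=\mathbf c/|\mathbf c|,\qquad S:=w\cdot x,\qquad\eps:=\max_i|w_i|.
\end{align*}

\begin{prpstn}\label{Ploc}
We have $|\mathbf c|=2\phi(a)+o(1)$, so that $w$ is well defined. Moreover, $\eps\to0$ and $\E\big[|S-a|-(S-a)f\big]\to0$.
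\end{prpstn}

\begin{proof}
Fix $r\in(0,1)$ and $d$. The function $G:=(T_rf)^{\le d}$ satisfies $\|G-T_rf\|_2\le r^d$ and $\Inf_i(G)\le\rho^{-2d}\Inf_i(T_\rho f)$. By Theorem \ref{Tinv}, the $L^2$ distance from $\iota T_rf$ to the $[-1,1]$-valued functions is at most $2r^d+o(1)$. As $d$ is arbitrary, this distance tends to zero. It still does so if $r=r_N$ tends to $1$ slowly enough. We obtain $F:\R^n\to[-1,1]$ with
\begin{align*}
\E F-\E f\to0,\qquad\big|\E[XF(X)]-\mathbf c\big|\to0,\qquad\E[F(X)F(Y)]-\Stab_\rho(f)\to0.
\end{align*}
For fixed $n$ these three functionals of $F$ are weakly sequentially continuous in $L^2$, since the Gaussian noise operator is compact. Also, $F$ is a weak limit of $\{-1,1\}$-valued functions. We may therefore take $F$ to be $\{-1,1\}$-valued, and Theorem \ref{Tborell} gives $|\mathbf c|=2\phi(a)+o(1)$.

Since $\rho^2\hat f(i)^2\le\Inf_i(T_\rho f)$, it follows that $\eps\to0$. By the central limit theorem, $\E|S-a|=2\phi(a)-a\E f+o(1)$. On the other hand, $\E[(S-a)f]=|\mathbf c|-a\E f$.
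\end{proof}

The bang-bang control associated with $f$ is $\bar f:=\sgn(S-a)$. Consider the Gaussian profiles
\begin{align*}
U(t)&:=\E[\sgn(Z'-a)\,|\,Z=t]=2\Phi\Big(\frac{\rho t-a}{\sqrt{1-\rho^2}}\Big)-1,\\
M(t)&:=\frac1{\sqrt{1-\rho^2}}\,\phi\Big(\frac{\rho t-a}{\sqrt{1-\rho^2}}\Big)=\phi(a)\sum_{j\ge0}\rho^jh_j(a)h_j(t),
\end{align*}
the last equality being Mehler's formula. The \emph{switching function} and its slope are
\begin{align*}
\sigma:=U(S)-U(a),\qquad\kappa:=U'(a)=2\rho M(a).
\end{align*}
The function $\sigma$ has the sign of $S-a$, and
\begin{align}\label{sigmasize}
c\min\{1,|S-a|\}\le|\sigma|\le C\min\{1,|S-a|\}.
\end{align}
We define the first order loss, the working scale and the rescaled variable by
\begin{align*}
L:=\E[|\sigma|-\sigma f]=\E\big[|\sigma|\,|f-\bar f|\big],\qquad\delta:=\max\{\eps,\sqrt L\},\qquad s:=\frac{S-a}{\delta}.
\end{align*}
By Proposition \ref{Ploc}, $\delta\to0$. We also write
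\begin{align*}
\beta:=\sum_iw_i^4\le\eps^2,\qquad\Gamma:=\frac{\rho}{\pi\sqrt{1-\rho^2}}.
\end{align*}
Note that $\kappa\phi(a)=\Gamma$ when $a=0$.

\section{Expansion of the objective functional}
In this section we expand $\Stab_\rho$ about a smoothed copy of $\bar f$, and then estimate the second variation. The smoothing removes the frequencies at which $S$ can behave like a lattice variable. Those frequencies are dealt with in Section \ref{Sstab}.

\subsection{The reference control}
Fix a small $\xi_0\in(0,1)$, depending only on $\rho$. Let $\chi$ be a smooth even real function, supported in $[-\xi_0,\xi_0]$ and equal to $1$ near the origin. Define $K$ by $\widehat K=\chi$, and put $H:=\sgn*K$. The function $H-\sgn$ decays faster than any power. All its moments vanish, because its Fourier transform vanishes near the origin. Set
\begin{align}
f_0&:=H(s)=\frac1\pi\int\frac{\sin t(S-a)}{t}\,\chi(\delta t)\,dt,\label{f0}\\
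D&:=\frac{K(s)}{\delta}=\frac1{2\pi}\int\cos t(S-a)\,\chi(\delta t)\,dt.\label{D}
\end{align}

\begin{lmm}\label{Lref}
The reference control $f_0$ has the following properties.
\begin{itemize}
\item[(i)] $\|T_\rho f_0-U(S)\|_2+\|T_\rho D-M(S)\|_2=O(\delta^2)$.
\item[(ii)] $\langle f_0,e\cdot x\rangle=O(\delta^2)$, uniformly over unit vectors $e\perp w$.
\item[(iii)] $\E f_0=\E f+O(\delta^2)$, and there is a continuous function $\gamma$ with $\gamma(0)=\Gamma/3$ such that
\begin{align*}
\Stab_\rho(f_0)+2U(a)\,\E[f-f_0]=\Lambda_\rho(\E f)+\gamma(a)\beta+O(\delta^3).
\end{align*}
\end{itemize}
\end{lmm}

\begin{proof}
All frequencies $t,t'$ below have modulus at most $\xi_0/\delta\le\xi_0/\eps$.

(i) We have $T_\rho e^{itS}=\prod_j(\cos w_jt+i\rho x_j\sin w_jt)$, and this product has modulus at most $e^{-ct^2}$. By Taylor's formula its logarithm is
\begin{align*}
i\rho tS-\tfrac12(1-\rho^2)t^2+O\big(|R|\,|t|^3+\eps^2t^4\big),\qquad R:=\sum_jw_j^3x_j .
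\end{align*}
Hence it differs from $e^{i\rho tS-(1-\rho^2)t^2/2}$ by at most $C(|R||t|^3+\eps^2t^4)e^{-ct^2}$, where $\|R\|_2\le\eps^2$. Insert this in (\ref{f0}) and (\ref{D}). In the resulting Gaussian integrals the cutoff can be removed at cost $O(e^{-c/\delta^2})$, after which they equal $U(S)$ and $M(S)$.

(ii) We have $\E[(e\cdot x)e^{itS}]=i\prod_j\cos(w_jt)\sum_je_j\tan(w_jt)$. Since $e\perp w$, the modulus is at most $C\eps^2|t|^3e^{-t^2/2}$. Now use (\ref{f0}).

(iii) The characteristic function of $(S(x),S(y))$ is
\begin{align*}
\prod_j\big(\cos w_jt\,\cos w_jt'-\rho\sin w_jt\,\sin w_jt'\big).
\end{align*}
Its logarithm is $-\frac12(t^2+2\rho tt'+t'^2)+\beta P(t,t')+O(\eps^4(t^2+t'^2)^3)$, where
\begin{align*}
P(t,t'):=-\frac{t^4+t'^4}{12}-\frac\rho3\,(t^3t'+tt'^3)-\frac{\rho^2}2\,t^2t'^2 .
\end{align*}
If $\xi_0$ is small, the last two terms of the logarithm are together at most half as large as the first. Let $\phi_\rho$ be the density of $(Z,Z')$. It follows that the characteristic function differs from that of the signed density $\phi_\rho+\beta P(\partial_1,\partial_2)\phi_\rho$ by at most $C\eps^4e^{-c(t^2+t'^2)}$. Both measures have bounded absolute second moments. So the integrals of $\sin t(z-a)\sin t'(z'-a)$ against them differ by at most
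\begin{align*}
C\min\big\{|tt'|,\ \eps^4e^{-c(t^2+t'^2)}\big\}\le C\eps^3|tt'|^{1/4}e^{-3c(t^2+t'^2)/4}.
\end{align*}
By (\ref{f0}), $\Stab_\rho(f_0)$ is, up to $O(\eps^3)$, the integral of $H(\frac{z-a}\delta)H(\frac{z'-a}\delta)$ against the signed density. This density is bounded in the Schwartz space and the moments of $H-\sgn$ vanish. Hence $H$ can be replaced by $\sgn$, one variable at a time, at cost $O(\delta^3)$. This gives
\begin{align*}
\Stab_\rho(f_0)=\Lambda_\rho(\E f)+\beta\iint\sgn(z-a)\sgn(z'-a)\,P(\partial_1,\partial_2)\phi_\rho\,dz\,dz'+O(\delta^3).
\end{align*}
The same argument in one variable gives $\E f_0=\E f-\frac\beta{12}\int\sgn(z-a)\phi^{(4)}(z)\,dz+O(\delta^3)$.

It remains to compute $\gamma(0)$. For $a=0$ we have $U(a)=0$, so $\gamma(0)$ is the double integral above. A centered Gaussian pair with variances $v_1,v_2$ and covariance $r$ has sign correlation $A:=\frac2\pi\arcsin(r/\sqrt{v_1v_2})$. On its density, $\partial_j^2$ acts as $2\partial_{v_j}$ and $\partial_1\partial_2$ acts as $\partial_r$. Evaluating at $(v_1,v_2,r)=(1,1,\rho)$,
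\begin{align*}
\gamma(0)=-\tfrac23A_{v_1v_1}-\tfrac{4\rho}3A_{v_1r}-\tfrac{\rho^2}2A_{rr}
=\frac{(-\rho+\frac23\rho^3)+\frac43\rho-\rho^3}{\pi(1-\rho^2)^{3/2}}=\frac\Gamma3.
\end{align*}
\end{proof}

Put $v:=f-f_0$ and $Q:=\langle v,T_\rho v\rangle$.

\begin{prpstn}\label{Pexp}
For each $r\in(0,1)$,
\begin{align}\label{vbounds}
\E|v|\le C\delta,\qquad\E|\sigma v|\le C\delta^2,\qquad\langle v,T_rv\rangle\le C_r\delta^2 .
\end{align}
Moreover,
\begin{align}\label{expansion}
\Stab_\rho(f)-\Lambda_\rho(\E f)=\gamma(a)\beta+2\langle\sigma,v\rangle+Q+o(\delta^2).
\end{align}
\end{prpstn}

\begin{proof}
By (\ref{sigmasize}) and Lemma \ref{Lslab}, $\E|f-\bar f|\le2\,\mathbb P(|s|\le1)+CL/\delta\le C\delta$. We also have $|\bar f-f_0|\le C(1+s^2)^{-2}$ and $|\sigma|\le C\delta|s|$. The first two bounds now follow from Lemma \ref{Lslab}(ii) and $L\le\delta^2$. The third follows from them and Lemma \ref{Lslab}(iii), since $v$ is uniformly bounded.

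Next, $\Stab_\rho(f)=\Stab_\rho(f_0)+2\langle T_\rho f_0,v\rangle+Q$. As $\|v\|_2\to0$, Lemma \ref{Lref}(i) gives $\langle T_\rho f_0,v\rangle=U(a)\E v+\langle\sigma,v\rangle+o(\delta^2)$. Lemma \ref{Lref}(iii) completes the proof.
\end{proof}

\subsection{The second variation}
The cube does not split into the direction $w$ and its orthogonal complement. The next lemma supplies such a splitting for functions of bounded degree. It makes no assumption on their influences. From now on $Z:=w\cdot X$.

\begin{lmm}\label{Llift}
Let $G=G_N$ have bounded degree and bounded $L^2$ norm, and let $j\ge0$ be fixed. Then
\begin{align}
\big\|\iota\big(h_j(S)G\big)-h_j(Z)\,\iota G\big\|_2&\to0,\label{lift}\\
\big\|D^{=j}-\phi(a)h_j(a)h_j(S)\big\|_2&\to0.\label{Dlevels}
\end{align}
\end{lmm}

\begin{proof}
Since $x_i^2=1$ on the cube,
\begin{align*}
Z\,\iota G-\iota(SG)=\sum_iw_i(X_i^2-1)\,\iota\partial_iG .
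\end{align*}
The summands are orthogonal, because all except the $i$th are affine in $X_i$. The squared norm of the sum is therefore $2\sum_iw_i^2\Inf_i(G)\le2\eps^2\deg(G)\|G\|_2^2\to0$. By (\ref{hyper}), multiplication by $S$ or by $Z$ is bounded on polynomials of bounded degree. Induction gives $\|Z^j\iota G-\iota(S^jG)\|_2\to0$, and (\ref{lift}) follows.

Taking $G=1$, we see that $h_j(S)$ differs from its part of degree $j$ by $o(1)$ in $L^2$. Let $M_J$ be the partial sum of Mehler's series up to an index $J\ge j$. By Lemma \ref{Lref}(i), the central limit theorem and (\ref{hyper}),
\begin{align*}
\|T_\rho D-M_J(S)\|_2=\|M(Z)-M_J(Z)\|_2+o(1).
\end{align*}
Projecting on degree $j$ and then letting $J\to\infty$ proves (\ref{Dlevels}).
\end{proof}

For a fixed integer $d\ge1$, put $g:=T_\rho v^{\le d}$. By (\ref{vbounds}),
\begin{align}\label{gbounds}
\|g\|_2\le\|v^{\le d}\|_2\le C_d\,\delta,\qquad0\le Q-\langle g,v\rangle\le\rho^{d/2}\langle v,T_{\sqrt\rho}\,v\rangle\le C\rho^{d/2}\delta^2 .
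\end{align}
The following trace estimate is what allows the first variation to absorb the second.

\begin{prpstn}\label{Pgap}
For every fixed $d$, we have $\E[g^2D]\le\frac12\rho\kappa\,Q+o(\delta^2)$.
\end{prpstn}

\begin{proof}
The function $g^2$ has degree at most $2d$, and $\|g^2\|_2=O(\delta^2)$. Applying (\ref{Dlevels}) and then (\ref{lift}) with $G=g/\delta$, we get
\begin{align*}
\E[g^2D]&=\phi(a)\sum_{j\le2d}h_j(a)\,\E\big[(\iota g)^2h_j(Z)\big]+o(\delta^2)\\
&=\phi(a)\,\E\big[(\iota g)^2\,\big|\,Z=a\big]+o(\delta^2).
\end{align*}
The last step holds because $\E[(\iota g)^2\,|\,Z]$ is a polynomial in $Z$ of degree at most $2d$.

Write $\iota v^{\le d}=\sum_{j+l\le d}h_j(Z)V_{j,l}$, where $V_{j,l}$ belongs to the $l$th chaos of $X-Zw$. By the Cauchy--Schwarz inequality and Mehler's formula,
\begin{align*}
\phi(a)\,\E\big[(\iota g)^2\,\big|\,Z=a\big]&=\phi(a)\sum_l\rho^{2l}\Big\|\sum_j\rho^jh_j(a)V_{j,l}\Big\|_2^2\\
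&\le M(a)\sum_{j,l}\rho^{j+2l}\|V_{j,l}\|_2^2 .
\end{align*}
Since $\sum_{j,l}\rho^{j+l}\|V_{j,l}\|_2^2\le Q$, the terms with $l\ge2$ contribute at most $\rho^2M(a)Q=\frac12\rho\kappa Q$.

It remains to show that $\|V_{j,l}\|_2=o(\delta)$ for $l\le1$. We have $\|V_{j,l}\|_2=\langle\iota v^{\le d},h_j(Z)\iota G\rangle$, where $G=\pm1$ if $l=0$, and $G=e\cdot x$ for some unit vector $e\perp w$ if $l=1$. As $h_j(S)G$ has degree at most $d$, (\ref{lift}) gives
\begin{align*}
\|V_{j,l}\|_2=h_j(a)\langle v,G\rangle+\big\langle v,(h_j(S)-h_j(a))G\big\rangle+o(\delta).
\end{align*}
The choice of $w$ makes $\langle f,e\cdot x\rangle=0$, so the first term is $O(\delta^2)$ by Lemma \ref{Lref}. For the second, $|h_j(S)-h_j(a)|\le C_j|\sigma|(1+|S|)^j$. By H\"older's inequality, (\ref{hyper}) and (\ref{vbounds}), it is at most $C_j\|\sigma v\|_{4/3}=O(\delta^{3/2})$.
\end{proof}

\section{Stability}\label{Sstab}
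We now compute the first variation at the scale $\delta$. Combining it with Proposition \ref{Pgap} gives the growth condition, from which the error estimate follows.

\subsection{Blow-up at the switching set}
Put $p:=g/\delta$, and let $\nu_N$ be $\delta^{-1}$ times the law of $(s,p)$. By Lemma \ref{Lslab}(ii), for even $k\ge0$, $s_0\in\R$ and $t\ge1$,
\begin{align}\label{tight}
\int_{\{|s-s_0|\le t\}}p^k\,d\nu_N\le C_{d,k}\,t,\qquad\int\frac{p^k}{1+s^2}\,d\nu_N\le C_{d,k}.
\end{align}
Let $\varpi_N$ be the probability measure on $[0,1]$ that places mass $w_i^2$ at $|w_i|/\delta$ for each $i$. We pass to a subsequence along which $\varpi_N\to\varpi$ weakly, $\nu_N\to\nu$ vaguely for every $d$, and the limits
\begin{align*}
\theta:=\lim\frac\eps\delta,\qquad b:=\lim\frac\beta{\delta^2},\qquad\ell:=\lim\frac L{\delta^2},\qquad q:=\lim\frac Q{\delta^2}
\end{align*}
exist. They satisfy
\begin{align}\label{normal}
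b\le\theta^2,\qquad\max\{\theta^2,\ell\}=1 .
\end{align}
By (\ref{tight}), the convergence $\nu_N\to\nu$ extends to continuous test functions bounded by $C(1+|p|)^k(1+|s|)^{-3}$. In particular, the marginal $\nu^0$ of $\nu$ in the variable $s$ does not depend on $d$.

\begin{lmm}\label{Lper}
There is $\omega\in[0,\theta]$, independent of $d$, with the following property. If $\omega>0$, then $\nu$ is invariant under $s\mapsto s+2\omega$. If $\omega=0$, then $\nu$ is invariant under all translations in $s$.
\end{lmm}

\begin{proof}
Define
\begin{align*}
\Theta(\xi):=\int\frac{1-\cos2\xi u}{u^2}\,d\varpi(u),
\end{align*}
where the integrand is $2\xi^2$ at $u=0$. Define $\Theta_N$ in the same way from $\varpi_N$. Then $\Theta_N\to\Theta$ locally uniformly, with all derivatives. If $\varpi$ has an atom at $0$, the only zero of $\Theta$ is the origin. Otherwise $\Theta(\xi)=0$ exactly when $\xi u\in\pi\Z$ for all $u$ in the support of $\varpi$, which lies in $[0,\theta]$. Thus the zero set of $\Theta$ is either $\{0\}$, in which case we put $\omega:=0$, or $(\pi/\omega)\Z$ for some $\omega\in(0,\theta]$.

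Let $x'$ be obtained from $x$ by reversing each bit independently with probability $\delta^2$. Let $s',p'$ be the values of $s,p$ at $x'$. Then
\begin{align*}
\E\big[e^{i\xi(s'-s)}\,\big|\,x\big]=\prod_j(1+z_j),\qquad z_j:=\delta^2\big(e^{-2i\xi w_jx_j/\delta}-1\big).
\end{align*}
Here $\sum_j|z_j|^2\le4\xi^2\delta^2$ and $\sum_jz_j=-\Theta_N(\xi)-i\delta^2\sum_jx_j\sin(2\xi w_j/\delta)$. The last term has $L^2$ norm at most $2|\xi|\delta$. So the product equals $e^{-\Theta_N(\xi)}+O(\delta)$ in $L^2$, locally uniformly in $\xi$.

Take $F$ with $\widehat F\in C_c^\infty(\R)$, and define $F_N$ by $\widehat F_N=e^{-\Theta_N}\widehat F$. By Fourier inversion, $\mathcal E:=\E[F(s')\,|\,x]-F_N(s)$ satisfies $\|\mathcal E\|_2=O(\delta)$. Given $x$, the variable $s'$ has mean $(1-2\delta^2)s-2\delta a$ and variance at most $4$. Chebyshev's inequality therefore gives $|\mathcal E|\le C/(1+s^2)$. Splitting at $|s|=t$ and using (\ref{tight}),
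\begin{align*}
\E|\mathcal E|\le C\delta(t\delta)^{1/2}+C\delta/t\qquad\forall t\ge1.
\end{align*}
Hence $\E|\mathcal E|=o(\delta)$.

Now let $\zeta\in C_c^1(\R)$. The point $x'$ is uniform, $\|F(s')\|_2=O(\delta^{1/2})$, and $\|p'-p\|_2^2\le4d\delta^2\|p\|_2^2$. Consequently,
\begin{align*}
\E[F(s)\zeta(p)]=\E[F(s')\zeta(p')]=\E[F(s')\zeta(p)]+o(\delta)=\E[F_N(s)\zeta(p)]+o(\delta).
\end{align*}
Let $\nu^\zeta$ be the marginal in $s$ of $\zeta(p)\,\nu$. Dividing by $\delta$ and passing to the limit, we find that $(1-e^{-\Theta})\widehat{\nu^\zeta}=0$ as a distribution.

We finish with the argument of Choquet and Deny \cite{CD}. The distribution $\widehat{\nu^\zeta}$ is supported on the zeros of $\Theta$. Convolve $\nu^\zeta$ with a Schwartz function whose Fourier transform is $1$ near one zero $\xi$ and vanishes near the others. The result is $e^{i\xi s}$ times a polynomial. It is bounded by (\ref{tight}), so the polynomial is constant. Thus $\widehat{\nu^\zeta}$ is a sum of point masses at the zeros of $\Theta$. This gives the stated invariance of $\nu^\zeta$ for every $\zeta$, and hence of $\nu$.
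\end{proof}

For $\omega>0$ we measure how far $\nu^0$ is from being carried by the odd multiples of $\omega$ by
\begin{align*}
\Delta:=\frac1{2\omega}\int_{[0,2\omega)}(s-\omega)^2\,d\nu^0(s).
\end{align*}
For $\omega=0$ we put $\Delta:=0$.

\begin{lmm}\label{Lfirst}
We have $\nu^0([0,2\omega))=2\omega\phi(a)$ and, for every $d$,
\begin{align}
\lim\delta^{-2}\,\E\big[|\sigma|-\sigma f_0\big]&=\tfrac13\kappa\phi(a)\omega^2-\kappa\Delta,\label{first0}\\
\lim\delta^{-2}\,\E\big[|\sigma+g|-(\sigma+g)f_0\big]&\le\tfrac13\kappa\phi(a)\omega^2+\tfrac12\rho q.\label{firstg}
\end{align}
\end{lmm}

\begin{proof}
Put $\sigma_N(s):=(U(a+\delta s)-U(a))/\delta$. The quantity under the limit in (\ref{firstg}) is $\int\psi_N\,d\nu_N$, where $\psi_N:=|\sigma_N(s)+p|-(\sigma_N(s)+p)H(s)$. These functions converge locally uniformly to
\begin{align*}
\psi(s,p):=|\kappa s+p|-(\kappa s+p)H(s).
\end{align*}
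Since $|\sigma_N(s)|\ge c\min\{|s|,1/\delta\}$,
\begin{align*}
|\psi_N|&\le2|p|\one_{\{|\sigma_N(s)|\le|p|\}}+C(|s|+|p|)\,|H(s)-\sgn s|\\
&\le C(1+|p|)^4\big((1+|s|)^{-3}+\delta^3\big).
\end{align*}
By (\ref{hyper}), the term with $\delta^3$ has $\nu_N$-integral $O(\delta^2)$. By (\ref{tight}), the limit in (\ref{firstg}) therefore exists and equals $\int\psi\,d\nu$. In the same way, the limit in (\ref{first0}) is $\int\psi(s,0)\,d\nu$.

Suppose $\omega>0$. Let $\bar\nu$ be $(2\omega)^{-1}$ times the restriction of $\nu$ to $[0,2\omega)\times\R$, and put $\Psi^\#(s,p):=2\omega\sum_{j\in\Z}\Psi(s+2\omega j,p)$. By Lemma \ref{Lper}, $\int\Psi\,d\nu=\int\Psi^\#d\bar\nu$ for integrable $\Psi$. Since $\pi/\omega>\xi_0$, Poisson summation gives $K^\#=1$. By (\ref{Dlevels}) and Proposition \ref{Pgap},
\begin{align}\label{moments}
\int d\bar\nu=\lim\E D=\phi(a),\qquad\int p^2\,d\bar\nu=\lim\delta^{-2}\E[g^2D]\le\tfrac12\rho\kappa q.
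\end{align}
As the moments of $H-\sgn$ vanish, $\int\psi(s,p)\,ds=p^2/\kappa$. For $|\xi|>\xi_0$, the Fourier transform of $\psi(\cdot,p)$ agrees with that of $|\kappa s+p|$, which is $-2\kappa\xi^{-2}e^{i\xi p/\kappa}$. Poisson summation now gives
\begin{align*}
\psi^\#(s,p)&=\frac{p^2}\kappa-\frac{4\kappa\omega^2}{\pi^2}\sum_{j\ge1}\frac{\cos\big(\pi j(s+p/\kappa)/\omega\big)}{j^2}\\
&=\frac{p^2}\kappa+\frac{\kappa\omega^2}3-\kappa\dist\Big(s+\frac p\kappa,\ \omega+2\omega\Z\Big)^2 .
\end{align*}
Integrating $\psi^\#(s,0)$ and $\psi^\#(s,p)$ against $\bar\nu$ and using (\ref{moments}) proves the claims.

If $\omega=0$, let $\bar\nu$ be the restriction of $\nu$ to $[0,1)\times\R$ and put $\Psi^\#:=\int\Psi\,ds$. Then (\ref{moments}) holds again and $\psi^\#=p^2/\kappa$, which gives the same conclusions.
\end{proof}

\subsection{The growth condition}
\begin{prpstn}\label{Pgrowth}
Along the subsequence chosen above,
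\begin{align}\label{growth}
\lim\frac{\Stab_\rho(f)-\Lambda_\rho(\E f)}{\delta^2}\le\gamma(a)\,b+\frac23\kappa\phi(a)\,\omega^2-(1-\rho)(\ell+\kappa\Delta).
\end{align}
\end{prpstn}

\begin{proof}
Since $\langle\sigma,v\rangle=\E[|\sigma|-\sigma f_0]-L$, formula (\ref{first0}) gives
\begin{align}\label{linear}
\lim\delta^{-2}\langle\sigma,v\rangle=\tfrac13\kappa\phi(a)\omega^2-(\ell+\kappa\Delta).
\end{align}
The constraint $|f|\le1$ implies
\begin{align*}
\langle\sigma,v\rangle+\langle g,v\rangle\le\E\big[|\sigma+g|-(\sigma+g)f_0\big].
\end{align*}
Divide by $\delta^2$ and use (\ref{linear}), (\ref{gbounds}) and (\ref{firstg}). We obtain $q-C\rho^{d/2}\le\ell+\kappa\Delta+\frac12\rho q$. Letting $d\to\infty$,
\begin{align*}
q\le\frac{2}{2-\rho}(\ell+\kappa\Delta)\le(1+\rho)(\ell+\kappa\Delta).
\end{align*}
Substituting this and (\ref{linear}) in (\ref{expansion}) gives (\ref{growth}).
\end{proof}

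The first main result follows.

\begin{thrm}\label{Trate}
For all $\rho,\mu_0\in(0,1)$ there exists $C>0$ such that
\begin{align*}
\Stab_\rho(f)\le\Lambda_\rho(\E f)+C\max_i\Inf_i(f)^2
\end{align*}
for every $n$ and every $f:\{-1,1\}^n\to[-1,1]$ with $|\E f|\le\mu_0$.
\end{thrm}

\begin{proof}
If not, there is a sequence with $|\E f|\le\mu_0$ and
\begin{align}\label{contra}
\Stab_\rho(f)-\Lambda_\rho(\E f)>N\max_i\Inf_i(f)^2 .
\end{align}
The left side is bounded, so the influences tend to zero and a subsequence is extremal. Apply Proposition \ref{Pgrowth}; its left side is nonnegative. If $\theta=0$, then $b=\omega=0$ and $\ell=1$ by (\ref{normal}), so its right side is negative. Thus $\theta>0$. Consequently $L=O(\eps^2)$, and the left side of (\ref{contra}) is $O(\eps^2)$.

Choose $i$ with $|w_i|=\eps$. By Proposition \ref{Ploc}, $\E|\partial_if|\ge|\hat f(i)|\ge c\eps$. Fix $B\ge4$. If $|S(x)-a|>B\eps$, then $\bar f(x)=\bar f(x^{\oplus i})$, and $|S-a|\ge B\eps/2$ at both points. For large $N$ it follows that
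\begin{align*}
\E\big[|\partial_if|\one_{\{|S-a|>B\eps\}}\big]\le\E\big[|f-\bar f|\one_{\{|S-a|\ge B\eps/2\}}\big]\le\frac{CL}{B\eps}\le\frac{C\eps}B .
\end{align*}
Take $B$ so large that this is at most $c\eps/2$. By the Cauchy--Schwarz inequality and Lemma \ref{Lslab}, $(c\eps/2)^2\le CB\eps\Inf_i(f)$. Hence $\eps=O(\Inf_i(f))$, which contradicts (\ref{contra}).
\end{proof}

\section{Exact optimality}
In this section $\E f=0$, so $a=0$. We show that a function at least as stable as majority makes all the estimates above sharp. This places it in a neighborhood of a majority of literals in which the growth condition holds without an error term.

\subsection{The majority function}
Directly from the definition of $\tau_m$,
\begin{align}\label{tau}
\tau_{m+2}=\frac m{m+1}\,\tau_m,\qquad\E|x_1+\dots+x_m|=m\tau_m .
\end{align}

\begin{lmm}\label{Lmaj}
As $m\to\infty$ through odd integers,
\begin{align*}
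\Stab_\rho(\Maj_m)-\Stab_\rho(\Maj_{m+2})\sim\frac{2\Gamma}{m^2},\qquad\Stab_\rho(\Maj_m)-\Lambda_\rho(0)\sim\frac\Gamma m .
\end{align*}
\end{lmm}

\begin{proof}
The coefficients of $\Maj_m$ of even degree vanish. Those of odd degree $k\le m$ have modulus $\tau_m\binom{(m-1)/2}{(k-1)/2}\big/\binom{m-1}{k-1}$, see \cite[Section 5.3]{OD}. Hence $W_{m,k}:=\|\Maj_m^{=k}\|_2^2$ satisfies
\begin{align*}
W_{m,k}=\frac mk\,\tau_k\,\tau_{m-k+1}\,\tau_m\to\frac{2\tau_k}{\pi k},\qquad
W_{m,k}-W_{m+2,k}=\frac{k\,W_{m,k}}{(m+1)(m-k+2)}.
\end{align*}
Since $W_{m,k}\le1$ and $m\le k(m-k+2)$, the last difference is at most $k^2/m^2$. The term of degree $m+2$ contributes at most $\rho^{m+2}$ to the stability. By dominated convergence,
\begin{align*}
m^2\big(\Stab_\rho(\Maj_m)-\Stab_\rho(\Maj_{m+2})\big)\to\frac2\pi\sum_{k\text{ odd}}\tau_k\rho^k=2\Gamma .
\end{align*}
The second claim follows by summation, because $\Stab_\rho(\Maj_m)\to\Lambda_\rho(0)$ by the central limit theorem.
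\end{proof}

Let $f^*=\sgn(z\cdot x)$ be a majority of $m$ literals, with $m$ odd. For $f\in\mathcal U_n$ put
\begin{align}\label{star}
S^*:=\frac{z\cdot x}{\sqrt m},\qquad\lambda:=\min\{1,|S^*|\},\qquad L^*:=\E\big[\lambda\,|f-f^*|\big].
\end{align}
Since $m$ is odd, $\lambda\ge m^{-1/2}$ and $\lambda^{-3}\le1+2m^{3/2}/(1+m(S^*)^2)$. By Lemma \ref{Lslab}(ii) and (\ref{hyper}), every $G$ of degree at most $d$ satisfies
\begin{align}\label{hardy}
\E\big[\lambda^{-3}G^4\big]\le C_d\,m\,\|G\|_2^4 .
\end{align}

\begin{lmm}\label{Llocal}
There exist positive numbers $c$ and $\eta$ such that, for all large odd $m$ and all $f\in\mathcal U_n$ with $L^*\le\eta/m$,
\begin{align*}
\Stab_\rho(f)\le\Stab_\rho(\Maj_m)-cL^* .
\end{align*}
\end{lmm}

\begin{proof}
We may assume that $f^*=\Maj_m$. Then $T_\rho f^*=\varsigma(x_1+\dots+x_m)$ with $\varsigma$ odd. If $x_1+\dots+x_{m-1}=j$, the identity $\partial_mT_\rho=\rho T_\rho\partial_m$ gives
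\begin{align*}
\varsigma(j+1)-\varsigma(j-1)=2\rho\,\mathbb P\big(y_1+\dots+y_{m-1}=0\,\big|\,x\big)\ge0 .
\end{align*}
The sum has conditional mean $\rho j$ and variance $V=(m-1)(1-\rho^2)$. By the local limit theorem for independent Bernoulli variables \cite[Chapter VII]{Petrov}, the probability is $2V^{-1/2}(\phi(\rho j/\sqrt V)+o(1))$, uniformly in $j$. It is thus at least $c/\sqrt m$ for $|j|\le\sqrt m$. Summing the increments, we get $f^*\,T_\rho f^*\ge c_1\lambda$ for some $c_1>0$. For $u:=f-f^*$ we have $u=-f^*|u|$, and so
\begin{align*}
\langle T_\rho f^*,u\rangle\le-c_1L^* .
\end{align*}
By H\"older's inequality and (\ref{hardy}),
\begin{align*}
\|u^{\le d}\|_2^2=\langle u,u^{\le d}\rangle
&\le\big(\E[\lambda|u|^{4/3}]\big)^{3/4}\big(\E[\lambda^{-3}(u^{\le d})^4]\big)^{1/4}\\
&\le C_d\,(L^*)^{3/4}m^{1/4}\|u^{\le d}\|_2 .
\end{align*}
Lemma \ref{Lslab}(iii) gives $\langle u,T_{\sqrt\rho}\,u\rangle\le CL^*$. Therefore
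\begin{align*}
\langle u,T_\rho u\rangle\le\big(C_d\sqrt{mL^*}+C\rho^{d/2}\big)L^*\le c_1L^*,
\end{align*}
provided we first take $d$ large and then $\eta$ small. The claim follows from $\Stab_\rho(f)=\Stab_\rho(f^*)+2\langle T_\rho f^*,u\rangle+\langle u,T_\rho u\rangle$.
\end{proof}

\subsection{The exactness result}
The last ingredient recovers the weights from the local law of $S$.

\begin{lmm}\label{Lrigid}
Let $w=w_N$ be unit vectors with $\eps=\max_i|w_i|\to0$ and $\eps^{-2}\sum_iw_i^4\to1$. Suppose that $S=w\cdot x$ satisfies
\begin{align}\label{oddlattice}
\eps^{-1}\E F(S/\eps)\to2\phi(0)\sum_{j\text{ odd}}F(j)
\end{align}
for every Schwartz function $F$. Then, for large $N$, there is $z\in\{-1,0,1\}^n$ with an odd number $m'$ of nonzero entries such that $|w-z/\sqrt{m'}|=o(\eps)$.
\end{lmm}

\begin{proof}
Put $\varphi(t):=\prod_i\cos w_it$. Choose $\widehat F$ smooth and even, with values in $[0,1]$, supported where $3\pi/4\le|\xi|\le5\pi/4$, and with $\widehat F(\pi)=1$. By Poisson summation, the right side of (\ref{oddlattice}) is $-2\phi(0)$. By Fourier inversion, the function $J(t):=-\widehat F(\eps t)\varphi(t)\one_{\{t>0\}}$ therefore satisfies
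\begin{align*}
\int J(t)\,dt\to\sqrt{2\pi}.
\end{align*}

Let $I:=\{i:|w_i|\ge2\eps/3\}$ and $V:=\sum_{i\in I}w_i^2$. As $\eps^{-2}\sum_iw_i^4\le V+\frac49(1-V)$, we have $V\to1$. Recall that $|\cos u|\le e^{-u^2/2}$ for $|u|\le\pi/2$. On the support of $J$ this gives
\begin{align*}
|J(t)|\le\exp\Big(-\frac12\sum_{i\in I}(|w_i|t-\pi)^2\Big)\le e^{-V(t-t_0)^2/2},\qquad t_0:=\frac\pi V\sum_{i\in I}|w_i| .
\end{align*}
The functions $e^{-V(t-t_0)^2/2}-J(t)$ are thus nonnegative, and their integrals tend to zero. They are uniformly Lipschitz, since $|\varphi'|\le1$. Hence $J(t_0)\to1$. It follows that $\varphi(t_0)\to-1$ and that $3\pi/4\le\eps t_0\le5\pi/4$ for large $N$.

Let $z_i$ be an integer nearest to $w_it_0/\pi$, so that $z_i\in\{-1,0,1\}$. From $|\varphi(t_0)|\le\exp(-\frac12|t_0w-\pi z|^2)$ we get $|w-\pi z/t_0|=o(\eps)$. Normalizing, $|w-z/\sqrt{m'}|=o(\eps)$. The sign of $\varphi(t_0)$ is $(-1)^{m'}$, so $m'$ is odd.
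\end{proof}

We come to the second main result.

\begin{thrm}\label{Texact}
For every $\rho\in(0,1)$ there exist positive numbers $m_0$ and $\eta_0$ with the following property. Let $m\ge m_0$ be odd, let $n$ be arbitrary, and let $f:\{-1,1\}^n\to[-1,1]$ satisfy
\begin{align}\label{hyp}
\E f=0,\qquad\max_i|\hat f(i)|\le\tau_m,\qquad\max_i\Inf_i(T_\rho f)\le\eta_0 .
\end{align}
Then $\Stab_\rho(f)\le\Stab_\rho(\Maj_m)$, with equality if and only if $f$ is a majority of $m$ literals.
\end{thrm}

\begin{proof}
Majorities of $m$ literals give equality. If the theorem fails, there are odd numbers $m\to\infty$ and functions $f$, none of them a majority of $m$ literals, such that
\begin{gather*}
\E f=0,\qquad\max_i|\hat f(i)|\le\tau_m,\qquad\max_i\Inf_i(T_\rho f)\to0,\\
\Stab_\rho(f)\ge\Stab_\rho(\Maj_m).
\end{gather*}
This sequence is extremal, and we pass to the subsequence of Section \ref{Sstab}.

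By Proposition \ref{Ploc}, $\eps^2\le\tau_m^2/|\mathbf c|^2=(1+o(1))/m$. Lemma \ref{Lmaj} and Proposition \ref{Pgrowth} give
\begin{align*}
\Gamma\theta^2\le\liminf\frac\Gamma{m\delta^2}\le\limsup\frac\Gamma{m\delta^2}\le\frac\Gamma3\,b+\frac{2\Gamma}3\,\omega^2-(1-\rho)(\ell+\kappa\Delta).
\end{align*}
Since $b\le\theta^2$ and $\omega\le\theta$, equality holds throughout. In view of (\ref{normal}),
\begin{align*}
\ell=\Delta=0,\qquad\theta=b=\omega=1,\qquad m\delta^2\to1 .
\end{align*}
In particular, $L=o(\eps^2)$, and $\delta=\eps$ for large $N$. By Lemmas \ref{Lper} and \ref{Lfirst}, the measure $\nu^0$ consists of a mass $2\phi(0)$ at each odd integer. Thus Lemma \ref{Lrigid} applies and provides $z$ and $m'$. Comparing the largest entries of $w$ and $z/\sqrt{m'}$ shows that $m'/m\to1$.

Let $f^*:=\sgn(z\cdot x)$, and use the notation (\ref{star}) with $m'$ in place of $m$. Where $|S-S^*|<\lambda/2$, we have $f^*=\bar f$ and $\lambda\le C|\sigma|$. Elsewhere $\lambda\le16\lambda^{-3}(S-S^*)^4$. By (\ref{hardy}),
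\begin{align*}
L^*\le CL+Cm'\,\big|w-z/\sqrt{m'}\big|^4=o(1/m').
\end{align*}
Lemma \ref{Llocal} now yields
\begin{align}\label{last}
cL^*\le\Stab_\rho(\Maj_{m'})-\Stab_\rho(\Maj_m).
\end{align}
If $m'>m$, the right side is negative by Lemma \ref{Lmaj}, which is impossible. If $m'=m$, then $L^*=0$ and $f=f^*$, which was excluded.

Hence $m'<m$, and (\ref{last}) and Lemma \ref{Lmaj} give $L^*\le C(m-m')/m^2$. On the other hand, by (\ref{tau}) and the bound on the coefficients of $f$,
\begin{align*}
\E\big[|S^*|\,|f-f^*|\big]=\E|S^*|-\langle S^*,f\rangle\ge\sqrt{m'}\,(\tau_{m'}-\tau_m)\ge c\,\frac{m-m'}m .
\end{align*}
By Hoeffding's inequality, the set $\{|S^*|>\log m\}$ contributes $O(m^{-2})$ to the left side. Its complement contributes at most $L^*\log m$. So $(m-m')/m\le C(m-m')m^{-2}\log m$, which is false for large $m$.
\end{proof}

\begin{crllr}\label{Cbool}
Let $\mathcal V_\rho(\tau)$ be the supremum of $\Stab_\rho(f)$ over all Boolean functions, in any number of variables, with $\E f=0$ and $\max_i\Inf_i(f)\le\tau$. For all large odd $m$ we have $\mathcal V_\rho(\tau_m)=\Stab_\rho(\Maj_m)$, and the maximizers are exactly the majorities of $m$ literals. Moreover,
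\begin{align*}
\mathcal V_\rho(\tau)=\frac2\pi\arcsin\rho+\frac{\rho}{2\sqrt{1-\rho^2}}\,\tau^2+o(\tau^2)\qquad\text{as }\tau\to0 .
\end{align*}
In particular, the exponent $2$ in Theorem \ref{Trate} cannot be increased.
\end{crllr}

\begin{proof}
For Boolean $f$, both $|\hat f(i)|$ and $\Inf_i(T_\rho f)$ are at most $\Inf_i(f)$. So Theorem \ref{Texact} applies once $m\ge m_0$ and $\tau_m\le\eta_0$. The expansion follows from Lemma \ref{Lmaj}, the relation $\tau_m^2\sim2/(\pi m)$, and the monotonicity of $\mathcal V_\rho$.
\end{proof}

\subsection{An application: the Condorcet paradox}\label{Scondorcet}
A function on $\{-1,1\}^n$ is \emph{transitive} if it is invariant under a transitive group of permutations of the variables. Suppose that $n$ voters rank three candidates independently and uniformly at random. The three pairwise contests, taken in cyclic order, are decided by a Boolean function $f$. The probability that the outcome is not a cycle is
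\begin{align}\label{kalai}
\tfrac34-\tfrac34\Stab_{-1/3}(f),
\end{align}
see \cite{Kalai} and \cite[Section 2.5]{OD}. It was shown in \cite{MOO} that no transitive rule beats majority by more than $o(1)$. The next result removes this error.

\begin{thrm}
Let $\rho\in(0,1)$. For all large odd $n$ and all transitive $f\in\mathcal U_n$, the following hold.
\begin{itemize}
\item[(i)] If $\E f=0$, then $\Stab_\rho(f)\le\Stab_\rho(\Maj_n)$.
\item[(ii)] Whatever the mean of $f$, we have $\Stab_{-\rho}(f)\ge\Stab_{-\rho}(\Maj_n)$.
\end{itemize}
In both cases equality holds only for $f=\pm\Maj_n$. In particular, for large odd $n$, the only transitive rules that maximize (\ref{kalai}) are $\pm\Maj_n$.
\end{thrm}

\begin{proof}
By transitivity, $\hat f(i)$ and $\Inf_i(T_\rho f)$ do not depend on $i$. Therefore
\begin{align*}
n|\hat f(i)|\le\E|x_1+\dots+x_n|=n\tau_n,\qquad n\Inf_i(T_\rho f)=\sum_kk\rho^{2k}\|f^{=k}\|_2^2\le C .
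\end{align*}
Theorem \ref{Texact} with $m=n$ proves (i), since a transitive majority of $n$ literals is $\pm\Maj_n$.

For (ii), write $f=f_e+f_o$ with $f_o(x):=\frac12(f(x)-f(-x))$. Then $\Stab_{-\rho}(f)=\Stab_\rho(f_e)-\Stab_\rho(f_o)$. The first term is positive unless $f_e=0$, and (i) applies to $f_o$.
\end{proof}

\section{Assumptions related to exactness}\label{Sassump}
We end by checking that the two restrictions in Theorem \ref{Texact}, expressed by $\eta_0$ and $m_0$, are both needed.

\begin{prpstn}
\leavevmode
\begin{itemize}
\item[(i)] For $\rho>1/\sqrt2$, the last condition in (\ref{hyp}) cannot be omitted.
\item[(ii)] For every large odd $m$, we have $\mathcal V_\rho(\tau_m)>\Stab_\rho(\Maj_m)$ when $\rho$ is close enough to $1$. Hence the threshold for $m$ in Corollary \ref{Cbool} cannot be chosen independently of $\rho$.
\end{itemize}
\end{prpstn}

\begin{proof}
The function $x_1x_2$ satisfies the first two conditions in (\ref{hyp}) for every $m$. Its stability is $\rho^2$, which exceeds $\frac2\pi\arcsin\rho$ for $1/\sqrt2<\rho<1$. With Lemma \ref{Lmaj}, this proves (i).

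For (ii) we balance the tribes function of Ben-Or and Linial, see \cite[Section 4.2]{OD}. Let $k$ be the least integer with $2^{2-k}\le\tau_m$, and let $r\le2^k$ be the least integer with $(1-2^{-k})^r\le\frac12$. Split $kr$ variables into $r$ blocks of size $k$, and let $A$ be the event that some block consists only of ones. Then $\frac12\le\mathbb P(A)\le\frac12+2^{-k}$, and each influence of $2\cdot\one_A-1$ is at most $2^{1-k}$.

Choose an initial segment $B$ of the lexicographic order with $\mathbb P(A\cap B)=\frac12$. The $j$th variable has influence at most $2^{1-j}$ on $2\cdot\one_B-1$. Thus $f:=2\cdot\one_{A\cap B}-1$ is balanced and
\begin{align*}
\max_i\Inf_i(f)\le2^{1-k}+2\,\mathbb P(A\setminus B)\le\tau_m,\qquad\sum_i\Inf_i(f)\le2k+2=O(\log m).
\end{align*}
The stability of a Boolean function equals $1$ at $\rho=1$, and its derivative there is the sum of the influences. For $\Maj_m$ this sum is $m\tau_m\sim\sqrt{2m/\pi}$. So for large $m$, the function $f$ is more stable than $\Maj_m$ when $\rho$ is close to $1$.
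\end{proof}

\end{document}
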